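\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\Fix{Fix}
\newtheorem{thm}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Sc}{\mathscr{S}}
\newcommand{\D}{\mathcal{D}}

\title{On torsion in simple locally compact groups.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The structure theory of locally compact groups assigns a central role to the class $\Sc$ of non-discrete, compactly generated, topologically simple, totally disconnected locally compact groups. The standard members of this class contain nontrivial elements of finite order, as do all centre-free simple Lie groups. We construct torsion-free groups in $\Sc$. As far as we know, no such group was known before. Our examples are abstractly simple, and every nonempty finite set of primes is the local prime content of continuum many of them. We prove that an example with a given local prime content can act properly and cocompactly on a locally finite tree if and only if at least two primes occur. We also prove an embedding theorem. Every countable torsion-free group, and every compactly generated torsion-free locally compact group with a core-free compact open subgroup, is a closed subgroup of a torsion-free group in $\Sc$.
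\end{abstract}

\section{Introduction.}

A topologically simple locally compact group is either connected or totally disconnected. The connected ones are the centre-free simple Lie groups. Among totally disconnected locally compact (t.d.l.c.) groups, the corresponding role is played by the class $\Sc$ of those that are non-discrete, compactly generated and topologically simple. This was made precise by Caprace and Monod \cite{CM}, and a general theory of $\Sc$ was developed by Caprace, Reid and Willis \cite{CRW}. A basic invariant of $G\in\Sc$ is its \emph{local prime content} $\pi(G)$, the set of primes $p$ for which $G$ has an infinite pro-$p$ subgroup. It is nonempty and finite \cite{CRW}. The class is large: Smith showed that it contains continuum many isomorphism types \cite{Smith}, and this was recently strengthened to continuum many local isomorphism types \cite{Local}.

The standard non-discrete simple groups all have torsion. A centre-free simple Lie group contains a circle. An isotropic simple algebraic group over a local field $k$ contains a central quotient of $\mathrm{SL}_2(k)$. Complete Kac--Moody groups over finite fields, Neretin's groups and the universal groups of Burger and Mozes \cite{BM1} contain the finite groups from which they are built. Likewise, Smith's product of two permutation groups contains both of them. This contrasts with the discrete case, where torsion-free simple groups that are finitely generated \cite{Camm}, and even finitely presented \cite{BM2}, have long been known.

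The closest results in the non-discrete case concern \emph{open} torsion-free subgroups. Simple $p$-adic Lie groups have such subgroups. Caprace and Radu proved that having one is an open condition in a suitable Chabauty space of cocompact groups of tree automorphisms \cite[Section 5.4]{CR}. However, to our knowledge it has remained open whether a group in $\Sc$ can itself be torsion-free. We show that it can, with any local prime content:

\begin{thm}\label{main}
For each nonempty finite set of primes $\pi$, there are $2^{\aleph_0}$ pairwise non-isomorphic topological groups $G\in\Sc$ that are torsion-free, abstractly simple, and satisfy $\pi(G)=\pi$.
\end{thm}

All our examples come from one construction, whose input is the following.

\begin{definition}\label{seed}
Let $S$ be a compactly generated t.d.l.c.\ group, possibly discrete or finite, acting transitively on a set $X$ with compact open point stabilizers $S_x$. Let $Z$ be the kernel of the action. Let $C$ be a nontrivial finite abelian group, and let $c:X\times S\to C$ be a map that is continuous in the second variable and satisfies
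$$c(x,ss')=c(x,s)+c(x\cdot s,s').$$
We call $\D=(S,X,C,c)$ a \emph{seed} if:
\begin{enumerate}
\item[(S1)] The point stabilizers generate $S$, and $S$ has at least four orbits on $X\times X$.
\item[(S2)] Every element of prime order in $S$ lies in $Z$.
\item[(S3)] If $z\in Z$ and $c(x,z)=0$ for all $x\in X$, then $z=1$.
\end{enumerate}
\end{definition}

\begin{definition}\label{group}
Let $\D=(S,X,C,c)$ be a seed. Fix two distinct orbits $E_1,E_2$ of $S$ on $X\times X$, both different from the diagonal, and put $E_i(x)=\{y\mid (x,y)\in E_i\}$. Each $E_i(x)$ is an orbit of $S_x$. So the sets $\{x\},E_1(x),E_2(x)$ are finite, nonempty and pairwise disjoint.

Let $T$ be the universal cover of the complete bipartite graph on two copies of $X\times C$. Thus each vertex of $T$ has a \emph{type} in $\{0,1\}$ and a \emph{colour} in $X\times C$, and has exactly one neighbour of each colour. Write $e(v,x,a)$ for the oriented edge from $v$ to its neighbour of colour $(x,a)$, and $\bar e$ for the reverse of an edge $e$. The edges leaving $v$ are partitioned into the \emph{blocks}
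$$B(v,x)=\{e(v,x,a)\mid a\in C\}\qquad x\in X.$$
We define $G_{\D}$ as the set of type-preserving automorphisms $g$ of $T$ for which there are elements $s_g(v)\in S$ and $\tau_g(v,x)\in C$ satisfying the following, for all vertices $v$ and all $x\in X$, $a\in C$:
\begin{gather}
e(v,x,a)\cdot g=e\big(v\cdot g,\ x\cdot s_g(v),\ a+\tau_g(v,x)\big),\label{affine}\\
\sum_{e\in B(v,x)}\partial_g(\bar e)=\big(\tau_g(v,x),\ c(x,s_g(v))\big).\label{carry}
\end{gather}
Here $\partial_g$ is the $C^2$-valued function on oriented edges given by
$$\partial_g\big(e(v,x,a)\big)=\Big(\sum_{y\in E_1(x)}\tau_g(v,y),\ \sum_{y\in E_2(x)}\tau_g(v,y)\Big).$$
\end{definition}

Equation \eqref{affine} determines $\tau_g$, and it determines $s_g(v)$ modulo $Z$. Since $c(x,zs)=c(x,z)+c(x,s)$ for $z\in Z$, equation \eqref{carry} and (S3) then determine $s_g(v)$ itself.

Let us check that $G_{\D}$ is a group. Let $g,h\in G_{\D}$, and write $s=s_g(v)$. Then $gh$ satisfies \eqref{affine} with
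\begin{equation}\label{chain1}
s_{gh}(v)=s_g(v)\,s_h(v\cdot g),\qquad \tau_{gh}(v,x)=\tau_g(v,x)+\tau_h(v\cdot g,x\cdot s).
\end{equation}
Since $E_i(x)\cdot s=E_i(x\cdot s)$, it follows that
\begin{equation}\label{chain2}
\partial_{gh}(e)=\partial_g(e)+\partial_h(e\cdot g)\qquad\text{for every oriented edge }e.
\end{equation}
So equation \eqref{carry} for $gh$ at $(v,x)$ is the sum of the equation for $g$ at $(v,x)$ and the equation for $h$ at $(v\cdot g,x\cdot s)$. Similarly, $g^{-1}$ satisfies \eqref{affine} with $s_{g^{-1}}(v\cdot g)=s^{-1}$, and its equation \eqref{carry} at $(v\cdot g,x\cdot s)$ is the negative of the equation for $g$ at $(v,x)$.

\begin{thm}\label{construction}
For each seed $\D$, the group $G_{\D}$ is a closed subgroup of $\Aut(T)$ which is transitive on unoriented edges. It is torsion-free, abstractly simple, and belongs to $\Sc$.
\end{thm}

Equation \eqref{carry} is a carrying rule, like that of an odometer. Its first coordinate says that a rotation of a block must leave a trace one step further out in the tree. This prevents the rotation from being induced by an element of prime order. The difficulty is to reconcile this with simplicity. If the blocks were only permuted freely, the edge stabilizers would generate a proper normal subgroup. So the group that permutes the blocks needs nontrivial point stabilizers, and it brings torsion of its own. The second coordinate of \eqref{carry} removes that torsion, by forcing the action on blocks to lift from $S/Z$ to $S$. Both carries are recorded in rotations of blocks, so no further source of torsion is introduced.

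When $S$ is finite, the tree is locally finite. In this setting there is an obstruction, and we show that it is the only one:

\begin{thm}\label{locfin}
Let $\pi$ be a finite set of primes. The following are equivalent:
\begin{enumerate}
\item Some torsion-free $G\in\Sc$ with $\pi(G)=\pi$ is a closed group of automorphisms of a locally finite tree, acting with finitely many orbits.
\item $|\pi|\geq 2$.
\end{enumerate}
In this case, $G$ can be chosen abstractly simple and transitive on the unoriented edges of a regular tree. For $\pi=\{2,3\}$, the tree can be taken to have degree $108$.
\end{thm}

Recall that a subgroup is \emph{core-free} if it contains no nontrivial normal subgroup of the ambient group. Infinite seeds give the following embedding theorem.

\begin{thm}\label{embedding}
Let $H$ be a torsion-free group which is either countable and discrete, or a compactly generated t.d.l.c.\ group with a core-free compact open subgroup. Then $H$ is isomorphic to a closed subgroup of a torsion-free, abstractly simple group in $\Sc$.
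\end{thm}

\subsection{Some remarks on the construction and its antecedents.}

Groups of tree automorphisms with prescribed local permutations were introduced by Burger and Mozes \cite{BM1}. The colouring we use, and the idea of allowing infinite degrees in order to obtain continuum many groups in $\Sc$, are due to Smith \cite{Smith}. Conditions that relate the local permutations at nearby vertices were studied by Banks, Elder and Willis \cite{BEW}, Tornier \cite{Tornier} and Reid \cite{Reid}. Those closest in form to \eqref{carry} are Radu's conditions on products of signs over spheres \cite{Radu}, although Radu's groups contain finite alternating groups. Defining a group by a congruence between two cocycles is a device that Hyde and Lodha use for simple groups of circle homeomorphisms \cite{HL}. Our proof of simplicity ends with a commutator argument of Tits \cite{Tits}, which we reproduce. The new ingredients are the rule \eqref{carry} and the seeds.

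For a finite seed, every discrete subgroup of $G_{\D}$ meets the compact vertex stabilizers trivially. So every discrete subgroup is free, and every lattice is cocompact. For a group in Theorem \ref{main} with $\pi=\{p\}$, every compact subgroup is pro-$p$ (Lemma \ref{sylow}). Our local actions are imprimitive, and we do not know whether a torsion-free group in $\Sc$ can act $2$-transitively on the boundary of a locally finite tree.

\section{Preliminaries.}

Groups act on the right, and we write $g^h=h^{-1}gh$ and $[g,h]=g^{-1}h^{-1}gh$. The stabilizer of a vertex $v$ or an edge $e$ in a group $G$ is denoted by $G_v$ or $G_e$.

\subsection{Groups acting on trees.}

Edges are oriented unless stated otherwise. Deleting $e$ and $\bar e$ from a tree $T$ leaves two components, and the \emph{half-tree} $T_e$ is the one containing the terminal vertex of $e$. An automorphism is \emph{supported in} $T_e$ if it fixes all vertices outside $T_e$. We give $\Aut(T)$ the topology of pointwise convergence on vertices. By Tychonoff's theorem, a closed subgroup whose orbits are all finite is compact.

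We use the following facts from \cite[Chapter I]{Serre}. A type-preserving automorphism either fixes a vertex or is \emph{hyperbolic}, which means that it acts as a nontrivial translation on a line, called its axis. If two type-preserving automorphisms have nonempty and disjoint fixed subtrees, then their product is hyperbolic.

A type-preserving group $G$ is \emph{locally transitive} if each $G_v$ is transitive on the edges leaving $v$. In this case, let $v,w$ be the endpoints of an edge $e$. By connectedness, $\langle G_v,G_w\rangle$ is transitive on unoriented edges. Since it contains $G_e$, it equals $G$.

\begin{lem}[Tits \cite{Tits}]\label{tits}
Let $T$ be a tree with all degrees at least $3$. Let $G\leq\Aut(T)$ be closed, type-preserving and locally transitive, and let $N$ be a nontrivial normal subgroup of $G$. Then $N$ contains every element of $G$ that is supported in a half-tree.
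\end{lem}

\begin{proof}
First we find a hyperbolic element $h\in N$. Let $g\in N\setminus\{1\}$, and suppose that $g$ is not hyperbolic. Choose a vertex $w$ that $g$ moves. The subtree $\Fix(g)$ lies in $T_d$ for some edge $d$ leaving $w$. Choose $k\in G_w$ with $d\cdot k\neq d$. Then $\Fix(g^k)\subseteq T_{d\cdot k}$ is disjoint from $\Fix(g)$, so $h=gg^k$ is hyperbolic.

Now let $r\in G$ be supported in $T_e$. The axis of $h$ contains vertices of both types, and each of them has a neighbour off the axis. So after conjugating $h$ in $G$, we may assume that the initial vertex of $e$ is on the axis and its terminal vertex is not. The half-trees $T_e\cdot h^i$ are then pairwise disjoint. Hence the products $rr^h\cdots r^{h^n}$ converge to an automorphism $u$, which lies in $G$ since $G$ is closed. We have $u=ru^h$, so $r=(uh^{-1}u^{-1})h\in N$.
\end{proof}

\subsection{Torsion-free groups.}

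\begin{lem}\label{sylow}
Let $G$ be a torsion-free t.d.l.c.\ group, and let $U$ be a compact open subgroup. Then $\pi(G)$ is the set of primes dividing the order of some finite continuous quotient of $U$. Moreover, every compact subgroup of $G$ is pro-$\pi(G)$.
\end{lem}

\begin{proof}
Suppose that $p$ divides the order of a finite continuous quotient of a compact subgroup $K$. Then a Sylow pro-$p$ subgroup of $K$ is nontrivial, hence infinite, so $p\in\pi(G)$. Conversely, an infinite pro-$p$ subgroup of $G$ meets $U$ in a nontrivial pro-$p$ subgroup, which survives in some finite continuous quotient of $U$.
\end{proof}

We also need two classical results on discrete groups.

\begin{thm}[Camm \cite{Camm}]\label{camm}
There are $2^{\aleph_0}$ pairwise non-isomorphic finitely generated, infinite, torsion-free simple groups.
\end{thm}

\begin{thm}[Higman, Neumann and Neumann \cite{HNN}; see {\cite[Theorem IV.3.1]{LS}}]\label{hnn}
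Every countable torsion-free group embeds in a $2$-generated torsion-free group.
\end{thm}

\section{The groups \texorpdfstring{$G_{\D}$}{G\_D}.}

In this section and the next two, we fix a seed $\D=(S,X,C,c)$ and write $G=G_{\D}$. Since $S$ is compactly generated and its point stabilizers are open, $X$ and $T$ are countable. All degrees in $T$ equal $|X||C|\geq 4$.

\subsection{Prescribing an element at one vertex.}

A \emph{local datum} is a triple $(s,\tau,f)$, where $s\in S$, $\tau:X\to C$ and $f:X\times C\to C^2$ satisfy
$$\sum_{a\in C}f(x,a)=(\tau(x),c(x,s))\qquad\text{for all }x\in X.$$
Since $|C|\geq 2$, we may choose $s$, $\tau$, and one value of $f$ on each set $\{x\}\times C$ arbitrarily, and then complete these choices to a local datum. We use this freedom repeatedly. By \eqref{carry}, each $g\in G$ has a local datum at each vertex $v$, namely
$$s=s_g(v),\qquad \tau(x)=\tau_g(v,x),\qquad f(x,a)=\partial_g\big(\overline{e(v,x,a)}\big).$$

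\begin{lem}\label{extension}
For each vertex $v$, every local datum is the local datum at $v$ of some $g\in G_v$.
\end{lem}

\begin{proof}
We choose local data $(s_w,\tau_w,f_w)$ at all vertices $w$, by induction on the distance from $v$. As we go, we define $g$ on the edges leaving $w$ by \eqref{affine}, using $s_w$ and $\tau_w$. This also defines $\partial_g$ on those edges. We begin with $v\cdot g=v$ and the given datum.

Let $w\neq v$, and let $e=e(w,x,a)$ be the edge from $w$ to its neighbour $u$ in the direction of $v$. The datum at $u$ has been chosen. It determines the following:
\begin{enumerate}
\item The image of $\bar e$, and hence the required image $e(w\cdot g,x',a')$ of $e$.
\item The value $b\in C^2$ of $f_u$ at the colour of $w$.
\item The value $b'=\partial_g(\bar e)$.
\end{enumerate}
Choose $s_w$ with $x\cdot s_w=x'$. Choose $\tau_w$ with $\tau_w(x)=a'-a$, and such that its sums over $E_1(x)$ and $E_2(x)$ are the two coordinates of $b$. This is possible because $\{x\},E_1(x),E_2(x)$ are nonempty and disjoint. Complete these to a local datum with $f_w(x,a)=b'$. Then \eqref{affine} at $w$ sends $e$ to its required image, and $\partial_g(e)=b$.

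The resulting map $g:T\to T$ is locally bijective and fixes $v$, so it is a type-preserving automorphism. Our choices ensure that $f_w(x,a)=\partial_g(\overline{e(w,x,a)})$ for every edge $e(w,x,a)$, whether it points towards $v$ or away from it. Hence \eqref{carry} holds at every vertex, and $g\in G$.
\end{proof}

\subsection{The topology of \texorpdfstring{$G_{\D}$}{G\_D}.}

The values $x\cdot s_g(v)$ and $\tau_g(v,x)$ are determined by the image of the single edge $e(v,x,0)$. Blocks and the sets $E_i(x)$ are finite. So, using \eqref{carry} for the last of them, each of the functions
\begin{equation}\label{functions}
g\mapsto x\cdot s_g(v),\qquad g\mapsto\tau_g(v,x),\qquad g\mapsto\partial_g(e),\qquad g\mapsto c(x,s_g(v))
\end{equation}
on $G$ depends only on the images of a fixed finite set of edges.

\begin{lem}\label{closed}
The group $G$ is closed in $\Aut(T)$, and its edge stabilizers are compact and open.
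\end{lem}

\begin{proof}
Suppose that $g_n\in G$ converge to $g\in\Aut(T)$. Each function in \eqref{functions} is eventually constant along this sequence. Fix a vertex $v$. The elements $s_{g_n}(v)$ eventually lie in one coset of a point stabilizer, so they have a cluster point $s\in S$. For each $x$, both $x\cdot s$ and $c(x,s)$ are locally constant functions of $s$. They therefore equal the eventual values of $x\cdot s_{g_n}(v)$ and $c(x,s_{g_n}(v))$. Hence \eqref{affine} and \eqref{carry} hold for $g$ with $s_g(v)=s$. As $v$ was arbitrary, $g\in G$.

Edge stabilizers are open by definition. If $g\in G$ fixes $e=e(v,x,a)$, then $s_g(v)\in S_x$. The orbits of $S_x$ on $X$ are finite, and so is $C$. Hence $G_e$ has finite orbits on the edges leaving $v$. Since $G_e=G_{\bar e}$, the stabilizers of two edges with a common endpoint are commensurable. By connectedness, all edge stabilizers are commensurable. So all orbits of $G_e$ are finite, and $G_e$ is compact.
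\end{proof}

\begin{lem}\label{vertex}
For each vertex $v$, the following hold:
\begin{enumerate}
\item The map $\sigma_v:G_v\to S$, $g\mapsto s_g(v)$, is a continuous surjective homomorphism with compact kernel.
\item $G_v$ is compactly generated.
\item $G_v$ is transitive on the edges leaving $v$, and it is generated by their stabilizers.
\end{enumerate}
In particular, $G$ is locally transitive, compactly generated, and generated by its edge stabilizers.
\end{lem}

\begin{proof}
{\bf Part 1}: The map $\sigma_v$ is a homomorphism by \eqref{chain1}, and it is surjective by Lemma \ref{extension}. For $x\in X$, let $S_x^0=\{s\in S_x\mid c(x,s)=0\}$. These are compact open subgroups of $S$, and their intersection is trivial by (S3). So their finite intersections form a base of neighbourhoods of the identity. The preimage of each $S_x^0$ is open by \eqref{functions}, so $\sigma_v$ is continuous. The group $\sigma_v^{-1}(S_x)$ is the stabilizer of the finite set $B(v,x)$, so it is compact by Lemma \ref{closed}. It contains the kernel of $\sigma_v$.

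{\bf Part 2}: The group $S$ is generated by $S_x$ and finitely many other elements. So $G_v$ is generated by the compact group $\sigma_v^{-1}(S_x)$ and lifts of those elements.

{\bf Part 3}: Let $M\leq G_v$ be generated by the stabilizers of the edges leaving $v$. For $s\in S_x$, an element of $G_v$ with local datum of the form $(s,0,f)$ fixes $e(v,x,0)$. By Lemma \ref{extension} and (S1) we get $\sigma_v(M)=S$, so $M$ is transitive on the blocks at $v$. Next, let $\tau$ vanish outside a single point $y$. An element of $G_v$ with local datum of the form $(1,\tau,f)$ rotates $B(v,y)$ by $\tau(y)$. It fixes the other blocks pointwise, so it lies in $M$. Thus $M$ is transitive on the edges leaving $v$. Since it contains their stabilizers, $M=G_v$.

The last assertion follows because $G=\langle G_v,G_w\rangle$ for adjacent vertices $v,w$.
\end{proof}

\section{The absence of torsion in \texorpdfstring{$G_{\D}$}{G\_D}.}

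\begin{prop}\label{torsionfree}
The group $G$ is torsion-free.
\end{prop}

\begin{proof}
Let $g\in G$ satisfy $g^p=1$ for a prime $p$. Then $g$ fixes a vertex. We show that whenever $g$ fixes a vertex $v$, it fixes all edges leaving $v$. Since $T$ is connected, this gives $g=1$.

The element $s_g(v)=\sigma_v(g)$ has order $1$ or $p$ in $S$. By (S2) it lies in $Z$. So $g$ preserves each block $B(v,x)$, and rotates it by $\tau_g(v,x)$.

Suppose that $\tau_g(v,x)\neq 0$ for some $x$. Then $g$ fixes no edge of $B(v,x)$, so every orbit of $\langle g\rangle$ in this block has exactly $p$ elements. For $e\in B(v,x)$, equation \eqref{chain2} gives
$$\sum_{j=0}^{p-1}\partial_g(\bar e\cdot g^j)=\partial_{g^p}(\bar e)=0.$$
Summing over one edge $e$ from each orbit, we find that the left side of \eqref{carry} vanishes. Its first coordinate is $\tau_g(v,x)$, which is a contradiction.
\end{proof}

\section{Simplicity of \texorpdfstring{$G_{\D}$}{G\_D}.}

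In view of Lemma \ref{tits}, our goal is to show that $G$ is generated by elements supported in half-trees. For an edge $e$, define
$$\delta_e:G_e\to C^2\times C^2\qquad \delta_e(g)=(\partial_g(e),\partial_g(\bar e)).$$
This is a continuous homomorphism by \eqref{chain2} and \eqref{functions}. It records all the interaction between the two sides of $e$.

\begin{lem}\label{splitting}
Each $g\in\ker\delta_e$ is the product of an element of $G$ supported in $T_e$ and an element of $G$ supported in $T_{\bar e}$.
\end{lem}

\begin{proof}
Let $h$ be the automorphism that agrees with $g$ on $T_e$ and with the identity on $T_{\bar e}$. Since $g$ fixes $e$, the automorphism $h$ satisfies \eqref{affine} with $s_h=s_g$, $\tau_h=\tau_g$ at vertices of $T_e$, and with $s_h=1$, $\tau_h=0$ at vertices of $T_{\bar e}$.

Let $d$ be an edge leaving a vertex of $T_e$. Then $\partial_h(\bar d)=\partial_g(\bar d)$. This is clear unless $d=\bar e$, and in that case both sides are zero, because $\partial_g(e)=0$. So \eqref{carry} holds for $h$ at vertices of $T_e$. Now let $d$ leave a vertex of $T_{\bar e}$. Then $\partial_h(\bar d)=0$. This is clear unless $d=e$, and in that case $\partial_h(\bar e)=\partial_g(\bar e)=0$. So \eqref{carry} holds at vertices of $T_{\bar e}$ as well. Hence $h\in G$, and $h^{-1}g$ is supported in $T_{\bar e}$.
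\end{proof}

The next lemma is where the fourth orbit in (S1) is used.

\begin{lem}\label{generation}
Let $K\leq G$ be the subgroup generated by the groups $\ker\delta_d$, where $d$ ranges over all edges. Then $\delta_e(K\cap G_e)=C^2\times C^2$ for every edge $e$, and $K=G$.
\end{lem}

\begin{proof}
Write $e=e(v,x,a)$. Let $i\in\{1,2\}$, $t\in C$ and $b\in C^2$. Choose $y\in E_i(x)$. By (S1) and transitivity, there is an $x'\in X$ such that $(x',y)$ lies neither in the diagonal nor in $E_1\cup E_2$. Note that $x,y,x'$ are distinct.

Let $\tau$ take the value $t$ at $y$ and vanish elsewhere. Choose a local datum $(1,\tau,f)$ with $f(x,a)=b$ and $f(x',0)=0$. By Lemma \ref{extension}, it is the local datum of some $g\in G_v$. This element fixes both $e$ and $d=e(v,x',0)$. Since $y\notin E_1(x')\cup E_2(x')$ and $f(x',0)=0$, we have $\delta_d(g)=0$. So $g\in K\cap G_e$. On the other hand, $\delta_e(g)$ equals $((t,0),b)$ if $i=1$, and $((0,t),b)$ if $i=2$. Such elements generate $C^2\times C^2$.

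Since $K$ also contains $\ker\delta_e$, it contains $G_e$. This holds for every $e$, so $K=G$ by Lemma \ref{vertex}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{construction}]
By Lemmas \ref{closed} and \ref{vertex}, $G$ is closed, locally transitive, compactly generated and t.d.l.c. It is torsion-free by Proposition \ref{torsionfree}. By Lemmas \ref{splitting} and \ref{generation}, it is generated by elements supported in half-trees. So it is abstractly simple by Lemma \ref{tits}.

Since $G\neq 1$, some $r\in G\setminus\{1\}$ is supported in a half-tree $T_e$. Any finite set of vertices is disjoint from $T_d$ for some edge $d$ in the orbit of $e$. So that set is fixed pointwise by a conjugate of $r$. Hence $G$ is not discrete.
\end{proof}

We also record the local prime content.

\begin{lem}\label{primes}
Suppose that $S$ is discrete, and that every prime dividing $|S_x|$ divides $|C|$. Then $\pi(G)$ is the set of primes dividing $|C|$.
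\end{lem}

\begin{proof}
We apply Lemma \ref{sylow} with $U=G_e$. By Lemma \ref{generation}, the group $C^4$ is a continuous quotient of $G_e$, which gives one inclusion.

For the other, put $n=|S_x||C|$. If $g\in G$ fixes one edge leaving a vertex $w$, then $g^{|S_x|}$ preserves each block at $w$. So $g^n$ fixes all edges leaving $w$. By induction, for $g\in G_e$ the element $g^{n^k}$ fixes all vertices within distance $k$ of $e$. Therefore every finite continuous quotient of $G_e$ has exponent dividing a power of $n$.
\end{proof}

\section{Finite seeds and locally finite trees.}

\begin{prop}\label{finiteseed}
Let $p\neq q$ be primes, and let $F$ be a finite field of characteristic $q$ containing a primitive $p$-th root of unity $\zeta$. Then there is a seed in which $S$ is a finite $\{p,q\}$-group, $X=F^2$ and $C=F\times\Z/p^2\Z$.
\end{prop}

\begin{proof}
Let $A$ be the group of pairs $\lambda=(j,t)\in\Z/p^2\Z\times F^2$, with product and action on $X=F^2$ given by
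$$(j,t)(j',t')=(j+j',\ \zeta^{j'}t+t'),\qquad x\cdot(j,t)=\zeta^jx+t.$$
The wreath product $F\wr_XA$ consists of the pairs $(\phi,\lambda)$ with $\phi:X\to F$ and $\lambda\in A$. Its product is
$$(\phi,\lambda)(\phi',\lambda')=\big(x\mapsto\phi(x)+\phi'(x\cdot\lambda),\ \lambda\lambda'\big).$$
Fix an $F$-linear map $J:F^2\to F^2$ with no eigenvector, for instance the companion matrix of an irreducible quadratic polynomial. Let $S$ be the set of $(\phi,\lambda)$, with $\lambda=(j,t)$, such that
\begin{equation}\label{moment}
\sum_{x\in X}\phi(x)=0,\qquad\sum_{x\in X}\phi(x)\,(x\cdot\lambda)=J(t).
\end{equation}
The first condition is clearly preserved by products. For a product of two elements of $S$, the second sum equals
$$\sum_{x\in X}\phi(x)\big(\zeta^{j'}(x\cdot\lambda)+t'\big)+\sum_{y\in X}\phi'(y)\,(y\cdot\lambda')=\zeta^{j'}J(t)+J(t')=J(\zeta^{j'}t+t').$$
So $S$ is a subgroup of the finite $\{p,q\}$-group $F\wr_XA$. It maps onto $A$: given $\lambda$, take for $\phi$ the indicator function of $J(t)\cdot\lambda^{-1}$ minus that of $0\cdot\lambda^{-1}$.

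Let $S$ act on $X$ through $A$. The kernel $Z$ consists of the elements with $t=0$ and $p\mid j$. For $s=(\phi,(j,t))$, put $c(x,s)=(\phi(x),j)$. This satisfies the cocycle identity and (S3).

{\bf Condition (S1)}: The point stabilizers contain $Z$, and $S/Z=F^2\rtimes\langle\zeta\rangle$. In this quotient, the normal closure of $\zeta$ contains $(\zeta-1)F^2=F^2$. So the point stabilizers generate $S$. The stabilizer of $0$ has $1+(|F|^2-1)/p$ orbits on $X$. Since $|F|\geq p+1$, this number is at least $p+3\geq 5$.

{\bf Condition (S2)}: Let $s=(\phi,(j,t))$ have prime order. Then $p\mid j$, so $s$ acts on $X$ as translation by $t$. Suppose that $t\neq0$. Then $s$ has order $q$, and the equation $s^q=1$ gives
$$\sum_{i=0}^{q-1}\phi(x+it)=0\qquad\text{for all }x\in X.$$
Let $\psi:F^2\to F$ be a linear functional with kernel $Ft$. It is constant on each orbit of the translation by $t$, and $\phi$ sums to zero on each such orbit. Applying $\psi$ to the second equation in \eqref{moment} therefore gives $\psi(J(t))=0$. So $t$ is an eigenvector of $J$, which is a contradiction. Hence $t=0$ and $s\in Z$.
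\end{proof}

\begin{proof}[Proof of Theorem \ref{locfin}]
Suppose that $|\pi|\geq2$, and choose distinct $p,q\in\pi$. Take the seed from Proposition \ref{finiteseed}. Enlarge $C$ by a direct factor $\Z/\ell\Z$ for each remaining prime $\ell\in\pi$, and keep the same map $c$. This is again a seed, and its tree is regular of finite degree. By Theorem \ref{construction} and Lemma \ref{primes}, the group $G_{\D}$ has the required properties. For $p=2$ and $|F|=3$, the degree is $|X||C|=9\cdot 12=108$.

Conversely, let $G$ be as in (1). It is non-discrete, so $\pi\neq\emptyset$ by Lemma \ref{sylow}. Suppose that $\pi=\{p\}$. Since $G\in\Sc$, it has no proper open normal subgroup. In particular, it preserves types. By Bass--Serre theory \cite[Section I.5]{Serre}, $G$ is the fundamental group of a finite graph of groups whose vertex and edge groups are compact and open in $G$. These groups are pro-$p$ by Lemma \ref{sylow}. The underlying graph is a tree, since otherwise $G$ would map onto a nontrivial free group with open kernel.

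Successively delete leaves whose vertex group equals the adjacent edge group. This does not change the fundamental group. More than one vertex remains, because an infinite profinite group has proper open normal subgroups. So $G=P*_BG_1$, where $P$ is a pro-$p$ group and $B$ is a proper open subgroup of $P$. Now $B$ lies in a normal subgroup of index $p$ in $P$. This gives a surjection $G\to\Z/p\Z$ that is trivial on $G_1$. Its kernel contains $B$, so it is open, which is a contradiction.
\end{proof}

\section{Infinite seeds and the embedding theorem.}

Call a t.d.l.c.\ group $L$ \emph{suitable} if it is non-compact, compactly generated and torsion-free, and has a core-free compact open subgroup $W$ with $L=[L,L]W$. For example, each group in Theorem \ref{camm} is suitable, with $W=1$.

\subsection{Seeds from suitable groups.}

\begin{lem}\label{infiniteseed}
Let $L$ be suitable, and let $m\geq2$. Let $S=L^m\rtimes\langle\theta\rangle$, where $\theta$ has order $m^2$ and permutes the $m$ factors cyclically. Let $X$ be the set of right cosets of $S_0=W^m\rtimes\langle\theta\rangle$. Let $C=S/L^m\cong\Z/m^2\Z$, and let $c(x,s)$ be the image of $s$ in $C$. Then $\D(L,m)=(S,X,C,c)$ is a seed.
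\end{lem}

\begin{proof}
The group $S$ is compactly generated, and $S_0$ is compact and open.

{\bf Condition (S1)}: In the quotient of $S$ by the normal closure of $S_0$, the $m$ commuting copies of $L$ are identified. So this quotient is an abelian quotient of $L$ in which $W$ dies, and hence it is trivial. The set $X$ is infinite and the orbits of $S_0$ on it are finite. So $S$ has infinitely many orbits on $X\times X$.

{\bf Condition (S2)}: Let $l\theta^j$ have prime order, where $l\in L^m$. Then $\theta^j$ is trivial or of prime order. So $m\mid j$, and $\theta^j$ is central in $S$. It follows that $l$ has finite order, so $l=1$. A central element of $S$ that lies in $S_0$ lies in $Z$.

{\bf Condition (S3)}: The group $Z\cap L^m$ is normal in $L^m$ and contained in $W^m$. Its coordinate projections are trivial because $W$ is core-free. So $Z\cap L^m=1$.
\end{proof}

\begin{lem}\label{lifting}
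Let $\D=(S,X,C,c)$ be a seed. Let $H\leq S$ be a closed subgroup such that $c(x,h)=0$ for all $x\in X$ and $h\in H$. Then $H$ is isomorphic to a closed subgroup of $G_{\D}$.
\end{lem}

\begin{proof}
Fix a vertex $v$ of type $0$. An element $h\in H$ acts on the complete bipartite graph of Definition \ref{group}: it acts trivially on the side of type $0$, and by $(x,a)\mapsto(x\cdot h,a)$ on the side of type $1$. Let $\hat h$ be the unique lift of this automorphism to $T$ that fixes $v$. Then $h\mapsto\hat h$ is a homomorphism. It is continuous, because $\hat h$ fixes a vertex $w$ as soon as $h$ fixes the first coordinates of the colours on the path from $v$ to $w$.

The automorphism $\hat h$ satisfies \eqref{affine} with $\tau_{\hat h}=0$, and with $s_{\hat h}$ equal to $h$ at vertices of type $0$ and to $1$ at vertices of type $1$. Both sides of \eqref{carry} vanish, so $\hat h\in G_{\D}$. Finally, $\sigma_v(\hat h)=h$. So $h\mapsto\hat h$ is a homeomorphism onto a retract of the closed subgroup $\sigma_v^{-1}(H)$, and a retract of a Hausdorff space is closed.
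\end{proof}

\subsection{Embedding into a suitable group.}

\begin{lem}\label{suitable}
Let $H$ be a compactly generated torsion-free t.d.l.c.\ group with a core-free compact open subgroup $U$. Then $H$ is isomorphic to a closed subgroup of a suitable group.
\end{lem}

\begin{proof}
Let $\Gamma$ be one of the groups in Theorem \ref{camm}. Let $P$ be the group of functions $\Gamma\to H$ with all but finitely many values in $U$, topologized so that $W=U^{\Gamma}$ is a compact open subgroup. For $h\in H$ and $y\in\Gamma$, let $h_y\in P$ take the value $h$ at $y$ and $1$ elsewhere. The group $\Gamma$ acts on $P$ by permuting coordinates, with $(h_y)^{\gamma}=h_{y\gamma}$.

The group $D=H/[H,H]U$ is discrete, abelian and finitely generated. Summing the images of the coordinates gives a $\Gamma$-invariant homomorphism $\Sigma:P\to D$, whose kernel contains $W$. Put
$$L=\ker\Sigma\rtimes\Gamma.$$
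This group is torsion-free and non-compact. We check the remaining conditions, and then embed $H$.

{\bf $W$ is core-free}: Let $N\leq W$ be normal in $L$. The projection of $N$ to the coordinate $y$ is a subgroup of $U$. It is normalized by every $h\in H$, since $h_yh_z^{-1}\in L$ for $z\neq y$. So it is trivial.

{\bf $L$ is compactly generated}: Let $Y\subseteq H$ be a finite set with $\langle U,Y\rangle=H$. Let $L_0\leq L$ be generated by $W$, $\Gamma$, and the elements $h_1^{-1}h_{\gamma}$, where $h\in Y$ and $\gamma$ ranges over a finite generating set of $\Gamma$. Put
$$H_0=\{h\in H\mid h_y^{-1}h_z\in L_0\text{ for all }y,z\in\Gamma\}.$$
This set contains $U$ and is closed under inversion. It contains $Y$, as we see by conjugating the elements $h_1^{-1}h_\gamma$ by $\Gamma$ and multiplying along paths in the Cayley graph. For $h,k\in H_0$ and distinct $y,z,w\in\Gamma$, we have
$$[h,k]_y=[h_yh_z^{-1},\,k_yk_w^{-1}]\in L_0,\qquad (hk)_y^{-1}(hk)_z=[k,h]_y\,(h_y^{-1}h_z)(k_y^{-1}k_z)\in L_0.$$
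So $H_0=H$, and $L_0$ contains $h_y$ for all $h\in[H,H]U$. Now take any element of $\ker\Sigma$. Multiplying by an element of $W$, we make its support finite. Multiplying by elements $h_y^{-1}h_1$, we then make its support lie in $\{1\}$. Its remaining value lies in $[H,H]U$. Hence $L_0=L$.

{\bf $L=[L,L]W$}: For $h\in H$, we have $h_1^{-1}h_{\gamma\gamma'}=(h_1^{-1}h_{\gamma'})(h_1^{-1}h_{\gamma})^{\gamma'}$. So $\gamma\mapsto h_1^{-1}h_\gamma$ induces a homomorphism $\Gamma\to L/[L,L]$, which is trivial because $\Gamma$ is perfect. Thus $[L,L]$ contains $\Gamma$ and all the elements $h_1^{-1}h_\gamma$. Together with $W$, these generate $L$.

{\bf The embedding}: Write $D=D_0\oplus\Z d_1\oplus\cdots\oplus\Z d_r$, where $D_0$ is finite of order $n$. Let $t_i\in H$ be a lift of $d_i$, and let $\nu_i(h)\in\Z$ be the $d_i$-coordinate of the image of $h\in H$. Choose distinct points $y_1,\dots,y_n,z_1,\dots,z_r\in\Gamma$, and put
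$$\iota(h)=\prod_{j=1}^n h_{y_j}\ \prod_{i=1}^r\big(t_i^{-n\nu_i(h)}\big)_{z_i}.$$
This is a continuous homomorphism $H\to P$ with $\Sigma(\iota(h))=0$. Evaluation at $y_1$ is a continuous left inverse. So $\iota$ is an isomorphism onto a closed subgroup of $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{embedding}]
By Theorem \ref{hnn}, the countable case reduces to the finitely generated discrete case. That case is an instance of the second one, with trivial compact open subgroup. So by Lemma \ref{suitable}, we may assume that $H$ is a closed subgroup of a suitable group $L$. Regard $L$ as the first factor of $L^2$ in the seed $\D(L,2)$. The map $c$ vanishes on $X\times L$, so Lemma \ref{lifting} embeds $H$ as a closed subgroup of $G_{\D(L,2)}$. This group has the required properties by Theorem \ref{construction}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $m$ be the product of the primes in $\pi$. For each group $L$ in Theorem \ref{camm}, put $G(L)=G_{\D(L,m)}$. By Theorem \ref{construction}, this is a torsion-free, abstractly simple group in $\Sc$. In this seed, $S$ is discrete and $|S_x|=|C|=m^2$. So $\pi(G(L))=\pi$ by Lemma \ref{primes}.

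It remains to count isomorphism types. Regard $L$ as the first factor of $L^m\leq S$, and let $O=\sigma_v^{-1}(L)$ for some vertex $v$. By Lemma \ref{vertex}, $\ker\sigma_v$ is compact and open, and $O/\ker\sigma_v\cong L$. So $O$ is a compactly generated open subgroup of $G(L)$. Since $L$ is discrete and torsion-free, $\ker\sigma_v$ is the largest compact subgroup of $O$. Therefore the topological group $O$ determines $L$.

The group $G(L)$ is second countable, so it has only countably many compact open subsets. Every compactly generated open subgroup is generated by one of them. Hence a given topological group is isomorphic to $G(L)$ for only countably many isomorphism types of $L$. There are $2^{\aleph_0}$ choices of $L$, so the groups $G(L)$ fall into $2^{\aleph_0}$ isomorphism types.
\end{proof}

\end{document}
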